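\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\setlist{topsep=0.3em,itemsep=0em}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newtheorem{mainconjecture}[mainresult]{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\rk}{rk}

\title{The fat minor conjecture for Halin graphs, outerplanar graphs, apex-forests, and more}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fat minor conjecture of Georgakopoulos and Papasoglu says that a graph with no fat $H$ minor is quasi-isometric to a graph with no $H$ minor. It is false in general, even for the octahedron. It has been confirmed for cycles and their disjoint unions, stars, $K_4^-$, $K_4$ and $K_{2,t}$.

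We prove the conjecture, in finite graphs, for every minor $H$ of a Halin graph. This covers the cases above, as well as all forests, outerplanar graphs, apex-forests and wheels. We first show that graphs excluding a fat Halin minor have the coarse Menger property. We then use this property to construct the quasi-isometry.
\end{abstract}

\section{Introduction}

Coarse graph theory asks how much of structural graph theory remains true when graphs are only considered up to quasi-isometry. Its version of a minor is a \emph{$K$-fat minor}, in which the parts of the model have to be at distance at least $K$ from each other unless they are incident. Much of the area grew out of the following conjecture of Georgakopoulos and Papasoglu~\cite{GP}.

\begin{mainconjecture}[Fat minor conjecture]\label{conj}
For every graph $H$ and every $K\in\mathbb N$ there is $\lambda$ such that every graph with no $K$-fat $H$ minor is $\lambda$-quasi-isometric to a graph with no $H$ minor.
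\end{mainconjecture}

Davies, Hickingbotham, Illingworth and McCarty~\cite{DHIM} disproved Conjecture~\ref{conj}. It fails already for the planar graph $K_{2,2,2}$~\cite{ADG26}, and for large grids it fails even if the target graph only has to exclude some larger minor~\cite{AD}. So the question is for which $H$ it holds. It is known for cycles~\cite{Man,GP}, stars~\cite{GP}, $K_4^-$~\cite{FP}, $K_4$~\cite{AJKW}, $K_{2,t}$~\cite{ADG25} and disjoint unions of cycles~\cite{ABBD}. For trees, Nguyen, Scott and Seymour~\cite{NSS3} obtained a quasi-isometry to a graph of bounded path-width.

The counterexamples are all built from the counterexample to the coarse Menger conjecture~\cite{NSS}. A class of graphs has the \emph{coarse Menger property} if for all $k,d$ there is $R$ such that, for any two vertex sets $X,Y$ of a graph in the class, there are either $k$ paths from $X$ to $Y$ pairwise at distance at least $d$, or at most $k-1$ balls of radius $R$ that meet all $X$--$Y$ paths. Albrechtsen~\cite{A} proved this property for graphs whose cycle space is generated by short cycles. As she recalls, coarse Menger theorems were originally meant to be a tool for Conjecture~\ref{conj}. In this paper we carry out that programme for a large class of excluded graphs.

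Let $H_h$ be the complete binary tree of height $h\ge1$ together with a path through its leaves from left to right. A \emph{Halin minor} is a minor of some $H_h$. These are precisely the minors of Halin graphs, that is, of plane trees with a cycle through their leaves.

\begin{mainresult}\label{main}
Let $\cH$ be a finite set of graphs, at least one of which is a Halin minor. For every $K$ there is $\lambda$ such that every finite graph with no $K$-fat minor in $\cH$ is $\lambda$-quasi-isometric to a graph with no minor in $\cH$.
\end{mainresult}

\begin{maincorollary}
In finite graphs, Conjecture~\ref{conj} holds whenever every component of $H$ is a minor of a Halin graph. In particular it holds for all forests, outerplanar graphs, apex-forests and wheels.
\end{maincorollary}

\begin{proof}
A plane graph in which every face shares a vertex with the outer face is a minor of some $H_h$~\cite[Section~3]{DNSS}. This includes Halin graphs and outerplanar graphs. Contracting the path of $H_h$ shows that apex-forests are Halin minors. Finally, $H_{h+1}$ contains two disjoint copies of $H_h$.
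\end{proof}

The first half of the proof is the following result. Divoux, Nguyen, Scott and Seymour~\cite{DNSS} proved it for graphs that exclude $H_h$ as an ordinary minor.

\begin{mainresult}\label{menger}
For all $h$ and $K$, the finite graphs with no $K$-fat $H_h$ minor have the coarse Menger property.
\end{mainresult}

Our proof of Theorem~\ref{menger} shares three ideas with~\cite{DNSS}: adding geodesics at decreasing scales, augmenting along almost geodesic paths, and ordering the leaves of a binary tree by a Ramsey argument. The additional difficulty is to find a \emph{fat} copy of $H_h$ when the process fails. The second half of the proof turns the coarse Menger property into an exact excluded minor. It borrows the folios of Robertson and Seymour~\cite{RS13} and the classical idea of pumping between two linked separations of the same type (compare~\cite{Thomas}).

Section~\ref{sec:prelim} collects definitions and known results, and Section~\ref{sec:sketch} outlines the argument. We prove Theorem~\ref{menger} in Section~\ref{sec:menger} and Theorem~\ref{main} in Section~\ref{sec:main}. Section~\ref{sec:end} discusses what remains open.

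\section{Preliminaries}\label{sec:prelim}

All graphs are finite. A quantity is \emph{bounded} if it has an upper bound that depends only on the constants in the statement being proved.

\subsection{Distances and fat minors}

We write $B(U,r)$ for the set of vertices at distance at most $r$ from $U$, and also for the subgraph it induces. A subgraph $W$ of $G$ is \emph{$(C,s)$-undistorted} if $d_W(u,v)\le C\,d_G(u,v)$ for all $u,v\in W$ with $d_G(u,v)\le s$. It is \emph{$(c,t)$-sparse} if no ball of radius $100t$ contains more than $c$ vertices of $W$ that are pairwise at distance at least $t$. A \emph{$\lambda$-quasi-isometry} is a map with $\lambda$-dense image that preserves distances up to a factor $\lambda$ and an additive error $\lambda$.

A \emph{$K$-model} of a graph $J$ is a family $(X_x:x\in V(J))$ of non-empty connected subgraphs such that $X_x$ meets $X_y$ if $xy\in E(J)$, and $d(X_x,X_y)\ge K$ for all other $x\ne y$. Let $\dot H$ be obtained from $H$ by subdividing every edge once. Then $H$ is a \emph{$K$-fat minor} if $\dot H$ has a $K$-model. The sets representing edges of $H$ can be taken to be paths, and we speak of \emph{branch sets} and \emph{branch paths}. Minors of $K$-fat minors are $K$-fat minors. If $G$ has no $K$-fat $H$ minor, then a graph $\lambda$-quasi-isometric to $G$ has no $K'$-fat $H$ minor, for some $K'=K'(K,\lambda)$~\cite{GP}.

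\subsection{Tree-width}

We use two known theorems.

\begin{theorem}[\cite{RS5}]\label{grid}
For every planar graph $H$ there is $w$ such that every graph of tree-width at least $w$ has an $H$ minor.
\end{theorem}

We write $w_h$ for such a number $w$ for $H=H_h$.

\begin{theorem}[\cite{NSS1}, see also \cite{Hick}]\label{ctw}
For all $k,r$ there is $\lambda$ with the following property. If $G$ has a tree-decomposition in which every bag is a union of at most $k$ sets of diameter at most $r$ in $G$, then $G$ is $\lambda$-quasi-isometric to a graph of tree-width at most $k$.
\end{theorem}

\subsection{Binary trees}

The \emph{rank} $\rk L$ of a set $L$ of leaves of a rooted binary tree is the largest height of a subdivided complete binary tree, rooted in the same direction, whose leaves lie in $L$. We put $\rk\emptyset=-1$. An easy induction gives $\rk(L\cup L')\le\rk L+\rk L'+1$. An integer-valued map $\varphi$ is \emph{spread} on the leaves of such a subtree if, after swapping the children of some nodes, it increases by at least $20$ from each leaf to the next.

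\begin{lemma}\label{ramsey}
If $\rk L$ is large enough in terms of $h$, then every map $\varphi\colon L\to\mathbb Z$ is constant or spread on the leaves of some such subtree of height $h$.
\end{lemma}

\begin{proof}
Suppose that all fibres have rank less than $h$. We show by induction that some rank $f(j)$ forces a spread subtree of height $j$. Choose a node whose two sides contain subsets $L_1,L_2$ of $L$ of rank at least $\rk L-1$. Let $\theta_i$ be least such that $L_i\cap\{\varphi\le\theta_i\}$ has rank at least $f(j)$, and say $\theta_1\le\theta_2$. If $\rk L$ is large, then $L_2\cap\{\varphi\ge\theta_2+20\}$ has rank at least $f(j)$. Apply induction to this set and to $L_1\cap\{\varphi\le\theta_1\}$.
\end{proof}

\section{Sketch of proof}\label{sec:sketch}

A subgraph that is sparse at one sufficiently large scale can be approximated by a fat minor (Lemma~\ref{sparse}). Inside such a subgraph the classical theorems of graph theory have fat consequences. To prove Theorem~\ref{menger}, we take $k$ distant paths and a sequence of augmenting jumps, and make the jumps sparse by shortcutting them at decreasing scales. If this fails near some vertex, then the finest shortcuts form a fat binary tree, and the coarser ones supply a path through its leaves (Lemma~\ref{straight}). Theorem~\ref{menger} and Lemma~\ref{sparse} then bound the tree-width up to quasi-isometry (Lemma~\ref{tw}).

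For Theorem~\ref{main} we allow \emph{long} edges, which can be used by a model but do not make their ends close. We aim for a quasi-isometric graph in which all edges are long, and all of whose models can be imitated in the original graph. Suppose that a part $A$ of the graph contains a part $A^*$ that supports the same partial models, and that their boundaries are joined by distant paths. Then $A$ can be detached and reattached by long edges (Lemma~\ref{replace}). If such paths do not exist, Theorem~\ref{menger} gives a separation with fewer balls, and we try again with those. This cuts every path of short edges that runs far down the tree-decomposition (Lemma~\ref{cut}). In what remains, each bag has one essential ball fewer, and we finish by induction.

\section{The coarse Menger property}\label{sec:menger}

\subsection{Sparse subgraphs}

\begin{lemma}\label{sparse}
For every $c$ there is $C$ such that the following holds for every $K$ and all sufficiently large $t$. If $U\subseteq G$ is $(c,t)$-sparse, then $G$ has a $K$-fat minor $F$, with branch sets and paths of diameter at most $2t$, and there is a map $\psi\colon V(U)\to V(F)$, such that:
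\begin{enumerate}[label=\rm(\roman*)]
\item every $u\in U$ is within distance $t$ of the branch set of $\psi(u)$;
\item for every edge $uv$ of $U$, some $\psi(u)$--$\psi(v)$ path in $F$ has all its branch sets in $B(u,10t)$;
\item the union of the branch sets and branch paths along any path of $F$ is $(C,K)$-undistorted.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a maximal set of vertices of $U$ pairwise at distance at least $t$. Between any two points of $N$ at distance at most $2t$ fix a geodesic, called a \emph{demand}. Colour the demands, with a number of colours depending only on $c$, so that demands of the same colour are more than $20t$ apart. We build a union $W$ of geodesics of length at most $2t$, called \emph{segments}, starting with the points of $N$. After $m-1$ steps, $W$ will be $(3^m,s_m)$-undistorted, where $s_m=t/100^m$.

For a demand $\gamma$, let $W_\gamma$ be the union of the segments meeting $B(\gamma,t)$. Suppose that the ends of $\gamma$ lie in different components of $W_\gamma$, and put $e=\lfloor s_m/8\rfloor$. Two vertices of $W\cap B(\gamma,e)$ at distance at most $s_m$ lie in the same component of $W_\gamma$. So $\gamma$ has a subpath $a\gamma b$, with ends at distance exactly $e$ from $W$ and inner vertices further away, such that nearest vertices $a',b'\in W$ to $a,b$ lie in different components. In particular $d(a',b')>s_m$. Add $a\gamma b$ and geodesics $a'a$ and $bb'$ as segments.

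The result is $(3^{m+1},s_{m+1})$-undistorted. Indeed, let $x$ be new and $d(x,y)=\delta\le s_{m+1}$. If $y$ is old, then $x$ lies on $a'a$, say. Then $d(x,a')\le\delta$ and $d(a',y)\le2\delta$, which gives a path of length at most $\delta+2\cdot3^m\delta$. If $x\in a'a$ and $y\in a\gamma b$, then $d(x,a)\le\delta$ and $d(a,y)\le2\delta$. The segments $a'a$ and $bb'$ are more than $s_{m+1}$ apart. The other cases are symmetric or trivial.

We treat the colours in turn. In one step we do this for all unsatisfied demands of the current colour; these additions are too far apart to interact. Each addition lowers the number of components of $W_\gamma$. By induction over the colours, the number of steps and the number of segments meeting a ball of radius $10t$ are bounded in terms of $c$. Let $m$ have its final value, and put $C=3^m$ and $L=CK+1$.

The ends of the segments divide $W$ into paths whose inner vertices have degree~2. For each such path of length at least $3L$, call what remains after removing $L$ edges at either end its \emph{middle}. The branch sets are the components left after deleting the edges and inner vertices of all middles. For large $t$ they have diameter at most $t$. For any two branch sets joined by a middle, choose one as a branch path. Non-incident parts are at distance at least $L$ in $W$, and hence at least $K$ in $G$. A path in $W$ of length less than $L$ traverses no middle, which gives (iii). Let $\psi(u)$ be the branch set containing a point of $N$ nearest to $u$. Then (i) and (ii) hold.
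\end{proof}

\subsection{Straightening walks}

Given a subgraph $P$, the \emph{height} of a vertex is its distance from $P$, and its \emph{foot} is a fixed nearest vertex of $P$.

\begin{lemma}\label{straight}
Given $h,K,k,C,t$, the following holds for all sufficiently large multiples $r$ of $8$. Let $G$ have no $K$-fat $H_h$ minor, and let $P$ be a $(C,100r)$-undistorted union of $k$ disjoint paths. Let $Q_1,\dots,Q_m$ be non-trivial walks such that
\begin{enumerate}[label=\rm(\alph*)]
\item $Q_1,\dots,Q_{m-1}$ end at height at most $r/2$, and
\item for each path in $P$ of length at most $100Cr$, at most six of the walks have a vertex of height less than $r$ with its foot on that path.
\end{enumerate}
Then $\{1,\dots,m\}$ can be partitioned into intervals $[a,b]$, each with a connected subgraph containing the start of $Q_a$ and the end of $Q_b$, so that the union of these subgraphs is $(1206,t)$-sparse and lies in $B(\bigcup Q_a,r/4)$.
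\end{lemma}

\begin{proof}
Let $n$ be large in terms of $h$ and $k$. Put $d_{n+1}=100(t+K)$ and $d_j=100d_{j+1}$, and let $r\ge100d_1$. In this proof \emph{far} means at distance at least $d_{n+1}$.

\medskip\noindent\textbf{The construction.}
We define sequences $W_0,\dots,W_n$ of geodesics, called \emph{beads}. Consecutive beads intersect unless a \emph{gap} is marked between them. The sequence $W_0$ lists the edges of $Q_1,\dots,Q_m$, with a gap between consecutive walks. The \emph{position} of such an edge is its index in $W_0$.

At stage $j$ we keep the first bead of $W_{j-1}$. Having kept $\beta$, we keep the last later bead $\beta'$ with $d(\beta,\beta')\le d_j$. We discard everything in between and insert a shortest $\beta$--$\beta'$ path. This new bead is a \emph{link}, with \emph{back parent} $\beta$ and \emph{front parent} $\beta'$, and it gets the position of $\beta'$. If there is no such $\beta'$ and $\beta$ is not last, then $\beta$ is followed by a gap; we keep the gap and the next bead. This defines $W_j$.

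A kept bead is more than $d_j$ away from all beads of $W_{j-1}$ that come after the next kept bead. Every vertex of a link is within $d_j/2$ of a parent. Every vertex of any bead is within $2d_1$ of the edge of $W_0$ with the same position.

The maximal gapless runs of $W_n$ are the desired subgraphs, provided that every ball of radius $2d_{n+1}$ meets at most six beads of $W_n$. So suppose that $B(o,2d_{n+1})$ meets seven. We shall find a $K$-fat $H_h$ minor.

\medskip\noindent\textbf{The tree.}
Call a bead of $W_j$ \emph{central} if it meets $B(o,2d_{j+1})$. Suppose that $W_j$ has seven central beads, where $j\ge1$. At most two of them are kept beads, so at least five are links. For any kept bead $\alpha$, at most four links have a parent that is $\alpha$ or next to $\alpha$ among the kept beads. Hence $\alpha$ is at least $d_j/2$ away from some central link, and $d(o,\alpha)\ge d_j/3$. So all central beads are links, and they lie in $B(o,2d_j)$. Their parents are at least eight central beads of $W_{j-1}$. By induction all this holds for every $j\ge1$.

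The \emph{relevant} beads of stage $n$ are the central ones. Those of stage $j-1$ are the parents of those of stage $j$. Two relevant beads of the same stage are \emph{$g$-apart} if at least $g$ relevant beads lie between them. From the above we get:
\begin{enumerate}[label=(F\arabic*)]
\item Relevant beads whose stages differ by at least $2$ are far.
\item If $\alpha,\alpha'$ have stage $j<n$ and are $2$-apart, then $\alpha$ is far from $\alpha'$ and from every link of stage $j+1$ with parent $\alpha'$.
\end{enumerate}
Let $\alpha$ precede $\alpha'$, and let them be $g$-apart. Then their front parents are $g$-apart. Any parent of $\alpha$ and any parent of $\alpha'$ are $(g-1)$-apart. The back parent of $\alpha$ and the front parent of $\alpha'$ are $(g+1)$-apart.

Let $h'$ be large. We grow a binary tree of height $h'$ from a relevant bead of stage $n$. From the bead $\beta$ of a node of depth $i$, follow back parents, and separately front parents, for $q_i=6\cdot2^{h'-i-1}$ steps. The two beads reached are those of its children, and they are $(q_i-1)$-apart. The node is represented by $\beta$ and the first four beads of both lines. Its two edges are represented by the two lines from their fourth bead on. The leaves are reached at stage $s=n-\sum q_i$. Each leaf is represented by its \emph{ray}, obtained by following front parents down to stage $0$. Since $q_i-1-\sum_{i'>i}q_{i'}=5$, (F1) and (F2) show that this is a $d_{n+1}$-fat model of the tree.

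Number the rays $1,\dots,N$ in order, where $N=2^{h'}$, and choose $n$ so that $s\ge N+5$. Let $\beta^a_j$ be the bead of stage $j$ in ray $a$. All beads of ray $a$ have the same position $p_a$, and $p_1<\dots<p_N$.

\medskip\noindent\textbf{The rim.}
We first note:
\begin{enumerate}[label=(F\arabic*),start=3]
\item Let $j\le s$ and $j<j'$. Every bead of $W_j$ of position greater than $p_{a+1}$ has distance at least $d_{j+1}/3$ from every bead of $W_{j'}$ of position at most $p_a$.
\end{enumerate}
Indeed, $\beta_j^{a+1}$ is kept at stage $j+1$. So the first bead is more than $d_{j+1}$ away from all beads of position at most $p_a$ kept at that stage. The second bead lies within $\sum_{i>j}d_i/2$ of these.

For $3\le i<N$, start at $\beta^i_{s-i}$ and follow $W_{s-i}$ up to its last bead of position $p_{i+1}$, or up to a gap if one comes earlier. Let $Z_i$ be the union of these beads, and call it \emph{open} in the second case. Each $Z_i$ is connected and meets ray $i$. If it is not open, it shares $\beta^{i+1}_{s-i-1}$ with $Z_{i+1}$. By (F3):
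\begin{itemize}
\item $Z_i$ and $Z_{i'}$ are far if $|i-i'|\ge3$;
\item $d(o,Z_i)\ge d_{s-i+1}/4$, by comparison with $\beta^1_s$, so $Z_i$ is far from all relevant beads of stage at least $s-i+2$;
\item for $a\ge i+3$, $Z_i$ is far from all beads of ray $a$ except possibly those of stages $s-i$ and $s-i+1$.
\end{itemize}

Put $D=10K$. Suppose we have a number $i_0\ge3$ and a set $L\subseteq[i_0,N-1]$ of leaves of large rank. Initially $i_0=3$ and $L=[3,N-1]$. For $a\in L$, walk through the beads of ray $a$ in order of decreasing stage until first coming within $D$ of $\bigcup_{i\ge i_0}Z_i$. Continue by a geodesic to a nearest $Z_i$, and put $\varphi(a)=i$. Call this walk, together with $\beta^a_s$, the \emph{tooth} of $a$. Since $\beta^a_{s-a}\subseteq Z_a$, we have $\varphi(a)\le a+1$.

Apply Lemma~\ref{ramsey}. If $\varphi$ is constant, with value $i$, on a set of large rank, then call $Z_i$ a \emph{transversal}. In that case set $i_0=i+10$, restrict $L$ to this set, discard its at most eleven leaves below $i_0$, and repeat.

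Suppose that we obtain very many transversals, and fix $w_h+1$ of the remaining rays. Every transversal meets the $D$-neighbourhood of each of them. Join two of these rays if the transversal contains a path between their $D$-neighbourhoods that otherwise avoids all $w_h+1$ neighbourhoods. This defines a connected graph. By the pigeonhole principle, $(w_h+1)^2$ transversals yield a common spanning tree $T$. Take one path from each of them, running through the edges of $T$ cyclically, and extend it to its two rays by geodesics.

These rungs are pairwise at distance at least $K$. Each comes closer than $K$ only to its own two rays, and only at the two stages belonging to its transversal. Cutting the rays between these stages, using (F1), gives a $K$-fat model of the Cartesian product of $T$ with a path on $w_h+1$ vertices. The crosses in this product form a bramble of order $w_h+1$, so it has an $H_h$ minor by Theorem~\ref{grid}. This is a contradiction.

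So, as $h'$ is large, at some point $\varphi$ is spread on a subtree of large height. The tooth of $a$ is at distance at least $D$ from all other teeth, and from all $Z_i$ with $i\ge i_0$ and $|i-\varphi(a)|\ge3$. Apply Lemma~\ref{ramsey} again, to the number of open $Z_i$ with $i<\varphi(a)$.

\medskip\noindent\textbf{Case 1:} \emph{This number is constant on a subtree of height $h$.}
Consider only the $Z_i$ from the least to the greatest value of $\varphi$ on that subtree. Consecutive ones intersect. Represent the leaf $a$ by its tooth together with the $Z_i$ with $|i-\varphi(a)|\le4$. Represent the edge between consecutive leaves $a,a'$ by the $Z_i$ with $\varphi(a)+4\le i\le\varphi(a')-4$. With the tree, this is a $K$-fat $H_h$ minor.

\medskip\noindent\textbf{Case 2:} \emph{This number is spread on a subtree of large height.}
Extend the tooth of $a$ through $Z_{\varphi(a)},Z_{\varphi(a)+1},\dots$ to the end of the first open one. The extended teeth are pairwise at distance at least $D$. The positions used by different extensions are separated by gaps, so they belong to different walks $Q_b$.

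The tree and the unextended teeth lie in $B(o,3d_1)$. Hence more than six walks meet $B(o,5d_1)$, and (b) forces $o$ to have height at least $7r/8$. By (a), every extended tooth reaches height $3r/4$. Stop it when it first does so, and continue along a geodesic to $P$, ending in $f_a$.

The stopping point is within $2d_1$ of a vertex of one of the walks belonging to $a$. That vertex has height less than $r$, and its foot is within $3Cr$ of $f_a$ along $P$. By (b), a path of length $10Cr$ in $P$ therefore contains $f_a$ for at most six leaves $a$. By Lemma~\ref{ramsey}, there is a subtree of height $h$ whose points $f_a$ lie on one path of $P$, in a planar order, and at least $10Cr$ apart along it.

Represent the leaf $a$ by its tooth and the subpath of radius $2Cr$ around $f_a$. Use the subpaths in between as edges. A vertex $y$ steps down one of the final geodesics has distance at least $\max(y,D-y)\ge K$ from the upper parts of the other teeth and from the non-incident parts of the tree. The remaining distances are large because $P$ is undistorted. So again we have a $K$-fat $H_h$ minor.
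\end{proof}

\subsection{Proof of Theorem~\ref{menger}}

We prove a slightly stronger statement.

\begin{theorem}\label{menger2}
For all $h,K,k$ there is $C$ such that for every $d$ there is $R$ with the following property. If $G$ has no $K$-fat $H_h$ minor and $X,Y\subseteq V(G)$, then there are either $k$ paths from $X$ to $Y$, each $(C,d)$-undistorted and pairwise at distance at least $d$, or at most $k-1$ balls of radius $R$ that meet all $X$--$Y$ paths.
\end{theorem}

\begin{proof}
For $k=1$ take a geodesic. Suppose that the statement holds for $k$, with constant $C$. Put $c=200C+2000$. Choose $t$ by Lemma~\ref{sparse} for $c$ and fatness $d$, choose $r\ge1000t$ by Lemma~\ref{straight}, and put $L=100Cr$. By induction we may assume that there are $X$--$Y$ paths $P_1,\dots,P_k$, pairwise disjoint, whose union $P$ is $(C,100r)$-undistorted.

Attach a pendant path of length $2r$ to every vertex of $X$, and another to every vertex of $Y$. Replace $X,Y$ by the sets of new leaves, and extend the $P_i$. This creates no $K$-fat $H_h$ minor. Indeed, among the sets of a model that lie in a pendant path and avoid its base, consider one furthest from the base. Two of its neighbours would both contain its vertex nearest to the base. So there is no such set, and the model restricts to $G$. Separating balls in the new graph give separating balls in $G$.

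A \emph{jump} is a walk from $X\cup P$ to $Y\cup P$ that stays at height at least $r$, except that at an end on $P$ it has a \emph{leg}: a geodesic of length $r$ from height $r$ to $P$. A sequence of jumps is \emph{$\ell$-augmenting} if the first starts in $X$, and each further one starts on the path $P_i$ on which its predecessor ends, at least $\ell$ before that end.

Let $z_i$ be the last vertex of $P_i$ in which a $2L$-augmenting sequence ends, or the first vertex of $P_i$ if there is none. We may assume that some $X$--$Y$ path $T$ avoids the balls $B(z_i,2L+4Cr)$. Each vertex of $T$ of height at most $r$ is \emph{early}, with its foot at least $2L$ before some $z_i$, or \emph{late}, with its foot after some $z_i$. No early vertex is adjacent to a late one. The start of $T$ is not late and its end is not early. So $T$ has a subpath of height at least $r$ from $X$ or an early vertex to $Y$ or a late vertex. Adding legs gives a jump, which cannot end on $P$ by the choice of the $z_i$. Hence some $2L$-augmenting sequence ends in $Y$.

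We thin out this sequence. From the end $y$ of a chosen jump, pass to the last jump that starts on the same path at least $L$ before $y$. The result is $L$-augmenting. If a later chosen jump ends on the same path in $y'$, then both its old and its new successor start after $y-L$. In particular $y'>y+L$. It follows that a path of length $L$ in $P$ contains at most one end and at most two starts of chosen jumps.

Remove the lower half of every leg. The resulting walks satisfy (a) and (b) of Lemma~\ref{straight}. Apply that lemma, and add the lower half-legs at the ends of the connected subgraphs it provides. These \emph{composite jumps} still form an $L$-augmenting sequence. Apart from their half-legs, they have height at least $r/4$. Their union $U$ with $P$ is $(c,t)$-sparse.

No $k$ balls of radius $12t$ separate $X$ from $Y$ in $U$. Otherwise they would lie in balls $B(z'_i,24t)$ with $z_i'\in P_i$. Take the first composite jump that ends in $Y$ or more than $L/2$ after some $z'_i$. It starts in $X$ or at least $L/2$ before some $z'_j$. Together with parts of $P_j$ and $P_i$, it joins $X$ to $Y$ and avoids the balls.

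Now take $F$ and $\psi$ from Lemma~\ref{sparse}. By (ii), no $k$ vertices separate $\psi(X\cap U)$ from $\psi(Y\cap U)$ in $F$. Menger's theorem gives $k+1$ disjoint paths in $F$. The corresponding subgraphs are pairwise at distance at least $d$, and by (i) each runs from a pendant path at $X$ to one at $Y$. In each of them take a shortest path between the original sets $X$ and $Y$. By (iii) these paths are undistorted, with a constant that does not depend on $d$.
\end{proof}

\subsection{Bounding the tree-width}

The exponential weights in the next proof are modelled on~\cite{ACK}.

\begin{lemma}\label{tw}
For all $h,K$ there are $\lambda,w$ such that every graph with no $K$-fat $H_h$ minor is $\lambda$-quasi-isometric to a graph of tree-width at most $w$.
\end{lemma}

\begin{proof}
We first show that for every $N$ there is $R$ with the following property. For any list of $N$ vertices, there are $w_h$ balls of radius $R$ whose removal leaves at most $3N/4$ of the list in each component.

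If not, apply Theorem~\ref{menger2} to every bipartition of the list into parts of size at least $N/4$. Each time we get $w_h+1$ paths that are $(C,200t)$-undistorted and pairwise $200t$ apart, where $t$ is ours to choose. The list and all these paths form a $(c,t)$-sparse subgraph, with $c$ independent of $t$. The graph $F$ from Lemma~\ref{sparse} has no $H_h$ minor. So $w_h$ of its vertices separate the images of the two parts of some such bipartition. But the $w_h+1$ paths for this bipartition give disjoint paths in $F$, a contradiction.

Put $q=w_h+1$, choose $a$ with $2^{a-2}\ge q$, and put $N=4q2^{3a}$. We decompose $G$ recursively. The current state is a connected set $S$ whose neighbourhood is covered by at most $N$ balls with radii in $\{R,2R,\dots\}$. A ball of radius $\ell R$ has \emph{level} $\ell$ and \emph{weight} $2^\ell$. Choose balls $B(s_1,R),\dots,B(s_q,R)$, of which $w_h$ separate the centres as above and one meets $S$. The next bag consists of $N(S)$ and the vertices of $S$ in these balls. Each component $S'$ of the rest of $S$ lies in a component $G'$ of $G-\bigcup B(s_i,R)$. We cover $N(S')$ as follows.

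Keep the at most $3N/4$ old balls centred in $G'$. Of the others, keep those centred within $aR$ of some $s_i$. If a remaining old ball has level $\ell$, then its intersection with $G'$ is covered by the $q$ balls $B(s_i,(\ell-a+2)R)$. Use these instead, omitting those of level less than $1$; this does not raise the weight. Add the balls $B(s_i,R)$.

Each ball other than those of the first kind is now assigned to some $s_i$ within $aR$ of its centre. Let $\ell$ be the highest level assigned to $s_i$. Discard those of level at most $\ell-2a$, as they lie in the largest one. If at least $2^{3a}$ remain, replace them by $B(s_i,(\ell+a)R)$, which again does not raise the weight. At most $N$ balls are left in total.

The total weight starts at $0$ and rises by at most $2q$ per step. It is a sum of at most $N$ powers of $2$, so it has at most $N$ ones in binary. For $b=N+2q+1$, every integer in $[2^b-2q,2^b)$ has more than $N$ ones. Thus the weight stays below $2^b$, and all radii are less than $bR$. Theorem~\ref{ctw} applies.
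\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:main}

Fix $h$. Throughout, $\cJ$ denotes a finite set of graphs containing $\dot H_h$.

\subsection{Networks}

A \emph{network} is a finite multigraph $\Gamma$ whose edges are \emph{short} or \emph{long}, with a list of \emph{roots}, which need not be distinct. Distances and balls refer to \emph{short paths}, those that consist of short edges. Connectivity refers to all edges. A vertex is \emph{active} if it is incident with a short edge. We regard a graph as a network with only short edges and no roots.

Models in $\Gamma$ may use any subdivision of its long edges into long edges. A \emph{partial $K$-model} of $J$ is a family $(X_x:x\in V(J))$ of possibly empty subgraphs such that:
\begin{enumerate}[label=(M\arabic*)]
\item $d(X_x,X_y)\ge K$ for distinct non-adjacent $x,y$;
\item $X_x$ is connected, or each of its components contains a root;
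\item $X_x$ contains every root at distance less than $K$ from it.
\end{enumerate}
Its \emph{pattern} records which $X_x$ are non-empty, which pairs intersect, which roots lie in each $X_x$, and how its components partition them. For a given number of roots there are boundedly many patterns, independently of $K$.

Let $\Gamma,\Gamma'$ have corresponding lists of roots. A partial model $M$ \emph{emulates} $M'$ if the same sets are non-empty, corresponding sets contain the same roots, and all intersections and connections between roots in $M'$ are present in $M$. We write $(\Gamma',K')\preceq(\Gamma,K)$ if every partial $K'$-model of a graph of $\cJ$ in $\Gamma'$ is emulated by a partial $K$-model in $\Gamma$. We call $(\Gamma,K)$ \emph{clean} if $\dot H_h$ has no $K$-model at distance at least $K$ from all roots. This property passes from $(\Gamma,K)$ to $(\Gamma',K')$.

\begin{lemma}\label{netmenger}
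Theorem~\ref{menger} holds for clean networks, with a radius that also depends on the number of roots.
\end{lemma}

\begin{proof}
Replace every long edge by a very long path. Choose $h'$ so that $H_{h'}$ contains more disjoint copies of $H_h$ than there are roots. The resulting graph has no $2K$-fat $H_{h'}$ minor, so Theorem~\ref{menger} applies. A ball centred inside a long edge can be moved to the nearer end.
\end{proof}

A network $\Gamma'$ is a \emph{$D$-reduction} of $\Gamma$ if the following holds. The long edges of $\Gamma$ are among the long edges of $\Gamma'$; we call all other edges of $\Gamma'$ \emph{new}. Each $v\in V(\Gamma)$ has a non-empty \emph{region} $R_v$, a subgraph of $\Gamma'$ with only new edges. The regions cover $V(\Gamma')$, and:
\begin{enumerate}[label=(R\arabic*)]
\item any two vertices of $R_v$ are joined in $R_v$ by at most $D$ edges, and $R_v$ is a single vertex if $v$ is inactive;
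\item $R_u$ and $R_v$ \emph{touch}, that is, intersect or are joined by a new edge, if $uv$ is a short edge, and only if $d_\Gamma(u,v)\le D$;
\item a long edge $uv$ of $\Gamma$ joins $R_u$ to $R_v$, and the root of $\Gamma'$ corresponding to a root $y$ lies in $R_y$.
\end{enumerate}
A \emph{$D$-resolution} of $(\Gamma,K)$ is a $D$-reduction $G$ without short edges such that $(G,1)\preceq(\Gamma,K)$.

We use the following facts freely. Reductions compose, with bounded constants, and $\preceq$ is transitive. Contracting disjoint connected subgraphs goes down in $\preceq$. A resolution remains one if we forget some roots. Two roots at distance less than $K$ coincide in every resolution, as we see by placing single-vertex sets for two non-adjacent vertices of $\dot H_h$ on them.

A \emph{$(p,n)$-layout with parameter $w$} is a rooted tree-decomposition of adhesion at most $w$, together with a partition of its tree into subtrees, called \emph{zones}, such that:
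\begin{itemize}
\item there are at most $w$ roots, and they lie in the root bag;
\item every path from the root to a leaf meets at most $n$ zones;
\item each zone has at most $w$ vertices of $\Gamma$ as its \emph{apices}, and in each of its bags the active vertices at distance more than $w$ from these apices are covered by $p$ sets of diameter at most $w$.
\end{itemize}
There is no restriction on the number of inactive vertices in a bag. The zones themselves form a rooted tree. We shall prove the following by induction on $p$.

\begin{theorem}\label{resolve}
For all $\cJ,p,n,w,K$ there is $D$ such that every clean $(\Gamma,K)$ that has a $(p,n)$-layout with parameter $w$ has a $D$-resolution.
\end{theorem}

Let $Y$ be a subnetwork that meets the rest of $\Gamma$ in boundedly many vertices. Take these, and the roots of $\Gamma$ in $Y$, as its roots. Then $Y$ inherits cleanness. It also inherits a layout, with the same $p$ and a bounded parameter, if we make its roots apices of all zones. This is because a geodesic of $\Gamma$ between vertices of $Y$ stays in $Y$ or passes through a root.

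Let $Y_1,Y_2,\dots$ be edge-disjoint subnetworks of this kind, and let $G_j$ be a resolution of $(Y_j,K)$. To \emph{plug in} $G_j$, delete the edges and non-root vertices of $Y_j$ and add $G_j$. Join each root of $Y_j$ to the corresponding root of $G_j$ by a short edge, or identify the two if the former is inactive in $Y_j$. The result $\Gamma^\circ$ is a reduction of $\Gamma$ in the obvious way.

\begin{lemma}\label{plug}
Distances less than $K$ between surviving vertices at most double in $\Gamma^\circ$, and $(\Gamma^\circ,2K+2)\preceq(\Gamma,K)$.
\end{lemma}

\begin{proof}
A short path of length less than $K$ through $Y_j$ joins roots that coincide in $G_j$, so it can be replaced by two edges. Given a partial model in $\Gamma^\circ$, replace its part in each $G_j$ by an emulation in $Y_j$. This preserves connections and intersections. Consider a short path of length less than $K$ between two of the new sets. Either it lies in one $Y_j$ and joins two sets of the emulation there, or by (M3) we may move each end supplied by some $Y_j$ along the path to a root of that $Y_j$. In the second case the two old sets were at distance less than $2K+2$. This gives (M1). The same argument, applied to a path from a new set to a root of $\Gamma$, gives (M3) and shows that no set gains a root.
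\end{proof}

If the $Y_j$ are the parts below some edges of the decomposition tree and $K>w$, then $\Gamma^\circ$ inherits a layout with the same $p$ and a bounded parameter. We put $G_j$ and the roots of $Y_j$ into one leaf bag, which belongs to the zone of its parent.

\subsection{Pieces}

From now on $Z$ is a fixed set of roots. A \emph{piece} is a set $A$ of edges, and $V(A)$ is the set of their ends. Its \emph{boundary} $\partial A$ consists of the vertices of $V(A)$ that are roots or are incident with an edge outside $A$. The other vertices of $V(A)$ form its \emph{interior}. A piece is a \emph{bridge} if its interior is connected and meets all its edges. It has \emph{order at most $k$ at radius $\rho$} if $\partial A\subseteq B(X\cup Z,\rho)$ for a set $X$ of at most $k$ \emph{centres}. By doubling $\rho$ we can choose $X\subseteq\partial A$.

\begin{lemma}\label{isolate}
Fix a set $E$ of edges and some disjoint non-empty subsets of it, called atoms. Call a subset of $E$ admissible if it contains or avoids each atom. Suppose that every atom lies in an admissible piece of order at most $k$ at radius $R$. Then the atoms can be covered by disjoint admissible pieces of order at most $k$ at a radius bounded in terms of $k$ and $R$.
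\end{lemma}

\begin{proof}
Put $\mu=4k+2$. Suppose that $A,B$ have orders at most $a,b\le k$ at radius $\rho$. We claim that $A\setminus B$ and $B\setminus A$ have orders summing to at most $a+b$ at radius $\mu\rho$.

Group the balls for $A$, $B$ and $Z$ into the components of their intersection graph. Groups meeting $Z$ cost nothing. A group with balls of both $A$ and $B$ can be charged to both differences. A group with only balls of $A$ is connected and avoids $\partial B$. So the edges at it are all in $B$ or all outside $B$, and only one difference needs it. The same holds with $A,B$ exchanged. This proves the claim.

Put $R_k=R$ and $R_{j-1}=\mu^{k+1}R_j$. For an atom $\alpha$, let $k(\alpha)$ be the least $j$ such that $\alpha$ lies in an admissible piece of order at most $j$ at radius $R_j$. Go through the atoms in order of non-increasing $k(\alpha)$, and choose such a piece whenever the atom is not yet covered. We get atoms $\alpha_i$ and pieces $A_i\supseteq\alpha_i$, where $\alpha_i$ avoids all earlier pieces. The pieces $B_j=A_j\setminus\bigcup_{i>j}A_i$ are disjoint, admissible and cover the atoms.

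Suppose that we subtract at most $k+1$ later pieces from $A_j$, in their order. When $A_i$ is subtracted from the current set $S$, the piece $A_i\setminus S$ contains $\alpha_i$. So its order at the radius in question is not less than $k(\alpha_i)$. By the claim, $S\setminus A_i$ still has order at most $k$, at radius $\mu^qR_{k(\alpha_i)}$ after $q$ subtractions. All these radii are at most $R^*=\mu^{k+1}R_0$.

Any $k+1$ vertices of $\partial B_j$ already lie in the boundary of such a set. So they cannot be pairwise more than $2R^*$ apart and all more than $R^*$ from $Z$. Hence $B_j$ has order at most $k$ at radius $2R^*$.
\end{proof}

\subsection{Free pieces}

In this subsection and the next we assume Theorem~\ref{resolve} for $p-1$. Let $(\Gamma,K)$ be clean, with a $(p-1,n)$-layout with parameter $w$. Assume that the vertices of $Z$ lie in all bags, are apices of all zones, and are sufficiently far apart in terms of all the constants. Given $\rho$, put
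\[
q=2\max_{J\in\cJ}|V(J)|,\qquad s=(q+12)(\rho+K),\qquad \sigma=10(s+w).
\]

A \emph{frame} for a piece $A$ is a list $x_1,\dots,x_m$ of vertices of $\partial A\cup Z$, including all of $Z$, such that:
\begin{itemize}
\item the $x_i$ are pairwise more than $\sigma$ apart;
\item the \emph{hulls} $B_i=B(x_i,\rho)$ cover $\partial A$;
\item every short path in $A$ between different hulls has length more than $10\sigma$.
\end{itemize}
The index $i$ is \emph{mobile} if $x_i$ is active and not in $Z$. Let $A^\bullet$ be the network with edge set $A$ in which $\partial A\cap B_i$ is identified to the $i$th root. This root is isolated if the set is empty.

In $A^\bullet$ we always use partial $(K+2\rho)$-models. Such a model \emph{lifts} to $\Gamma$ when we replace each root by its hull. By (M3), a lifted set at distance less than $K$ from a hull contains that hull. So the lifted sets satisfy (M1) for $K$ in $\Gamma$.

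A framed bridge $A$ is \emph{free} if there is a piece $A^*\subseteq A$, framed with hulls $B_1^*,\dots,B_m^*$, and there are connected subgraphs $T_1,\dots,T_m$ pairwise at distance at least $K$, such that:
\begin{itemize}
\item every partial model in $A^\bullet$ is emulated in $A^{*\bullet}$;
\item $T_i\supseteq B_i\cup B_i^*$ for all $i$;
\item for mobile $i$, we have $T_i\supseteq V(A)\cap B(x_i,s)$ and $d(x_i,V(A^*))>s+\rho$.
\end{itemize}

The network $A^\bullet$ is clean and has a $(p-1,n)$-layout, so it has a resolution $G_A$. To \emph{replace} $A$, delete its edges and interior, and add $G_A$. If $x_i$ is inactive, identify it with the $i$th root of $G_A$. Otherwise add a \emph{hub} $c_i$, joined by short edges to $x_i$ and to all of $\partial A\cap B_i$. For mobile $i$, join $c_i$ to the $i$th root of $G_A$ by a long edge $e_i$. For $x_i\in Z$, identify $c_i$ with that root. As the vertices of $Z$ are far apart, no two hubs get identified.

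\begin{lemma}\label{replace}
Let $\Gamma^\circ$ arise by replacing disjoint free bridges with frames of length at most $m$. Put $K^\circ=30\sigma$.
\begin{enumerate}[label=\rm(\roman*)]
\item Distances of at most $10\sigma$ between surviving vertices at most double.
\item $\Gamma^\circ$ is a reduction of $\Gamma$ with bounded constant. It has a $(p-1,n)$-layout whose parameter is bounded independently of $n$.
\item $(\Gamma^\circ,K^\circ)\preceq(\Gamma,K)$.
\item Suppose that $\cJ$ contains the edgeless graph on $m$ vertices. Then any $m$ connected subgraphs of $\Gamma^\circ$ that are pairwise $K^\circ$ apart yield connected subgraphs of $\Gamma$ that are pairwise $K$ apart. Each new subgraph contains every surviving vertex $x$ of the old one, and contains $B(x,\rho)$ if $x\in Z$ or $d(x,Z)>\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each excursion of such a path into a replaced bridge returns to the same hull, and can be rerouted through the hub.

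(ii) Interior vertices get their regions in $G_A$. A vertex of $\partial A\cap B_i$ gets itself, $c_i$, $e_i$ and the region of the $i$th root, where these exist. Then (R1)--(R3) are immediate.

For the layout, let $\tau_A$ be the subtree of nodes whose bags meet the interior of $A$. An edge of the tree lies in at most $w$ of these subtrees. Put the roots of $G_A$ into all bags of $\tau_A$, and put $G_A$ into a new leaf bag attached to $\tau_A$. Put each mobile hub into those bags of $\tau_A$ that meet its hull. The adhesion stays bounded. The only new active vertices are hubs. A hub in a bag is adjacent to $Z$, or its hull contained an active vertex of that bag. So by (i) the $p-1$ sets and the apices can be carried over, with bounded diameters.

(iii) Take a partial $K^\circ$-model $(X_x)$. Keep its surviving vertices and edges, and replace each hub by its hull. For every replaced $A$, emulate the part in $G_A$ first in $A^\bullet$ and then in $A^{*\bullet}$, and lift it to $\Gamma$.

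It remains to join $B_i$ to $B_i^*$. These hulls coincide if $x_i\in Z$. If they do not coincide, then $B_i^*$ lies in the interior of $A$. Choose a $B_i$--$B_i^*$ path in $T_i$. It lies in $A$, and has no inner vertex in $V(A^*)$. If $x_i$ is inactive, add this path to all sets that contain $x_i$.

Let $i$ be mobile, and put $s_0=8(\rho+K)$. Replace the path, up to its last vertex at distance $s_0+(q+1)K$ from $x_i$, by a geodesic from $x_i$. This geodesic lies in $T_i$. The sets $X_x$ meet the subdivided edge $e_i$ in intervals, which have at most $q$ endpoints inside $e_i$. Add further points to get exactly $q$. Map $c_i$, these points, and the other end of $e_i$, in order, to the vertices of the geodesic at distances $s_0,s_0+K,\dots,s_0+(q+1)K$ from $x_i$. Transfer the intervals accordingly. The sets containing $c_i$ also get the \emph{initial part}, up to distance $s_0$. Those containing the other end of $e_i$ get the rest of the path.

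The new sets have all the required connections and intersections. To check (M1), let $u$ and $v$ belong to the new sets for $x$ and $y$, with $d(u,v)<K$. We must show that $x,y$ are equal or adjacent. Call a vertex of a new set \emph{shallow} if it was put there as a survivor, as part of a hull $B_i$, or as part of an initial part. It is then within $s$ of a survivor that lies in or next to the old set. So if $u,v$ are both shallow, (i) gives $d_{\Gamma^\circ}(X_x,X_y)<K^\circ$, as required.

Now let $u$ be a non-shallow vertex supplied by $A$. It is interior to $A$, and at least $s_0$ away from every mobile $x_i$. Suppose first that $v$ is also supplied by $A$. Different $T_i$ are $K$ apart, and the lifted sets satisfy (M1). If $u,v$ both belong to the $i$th path and its two hulls, then comparing their distances from $x_i$ shows that $X_x,X_y$ share a point of $e_i$; for non-mobile $i$ they share the root. If one is in a lifted set and the other on the $i$th path or in $B_i$, then both are closer than $K$ to $B_i^*$. Then $X_x,X_y$ share the $i$th root of $G_A$.

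Otherwise $v$ is not interior to $A$, or it lies in a hull $B(x',\rho)$ whose centre $x'$ is not. So $u$ is within $K+\rho$ of some $\partial A\cap B_i$, and this forces $x_i\in Z$. In the first case a geodesic from $u$ to $v$ meets $B_i$. In the second case $x'=x_i$, so $v\in B_i$. Either way, the set for $x$ contains $B_i$, and we may replace $u$ by a shallow vertex of it that is no further from $v$. Doing the same for $v$ if necessary, we reach a case already treated.

Taking $v$ to be a root gives (M3), and shows that no set gains a root.

(iv) Use the same construction, ignoring the roots. Treat the additional balls $B(x,\rho)$ like hulls of other bridges.
\end{proof}

\subsection{The cutting lemma}

\begin{lemma}\label{cut}
For all $w,K$ there is $\Lambda$ such that for every $n$ there are $\Delta,D$ with the following property. Let $(\Gamma,K)$ be clean, with a $(p-1,n)$-layout with parameter $w$. Let $Z$ be a set of roots that are pairwise at least $\Delta$ apart, lie in all bags, and are apices of all zones. Suppose that each active $v\notin Z$ occurs only in one zone $\zeta(v)$ and in children of that zone.

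Then $(\Gamma,K)$ has a $D$-resolution such that, whenever the image of a root $y$ lies in $R_v$, there is a short path of length at most $D$ in $\Gamma$ from $y$ to $v$ or to $Z$ along which $\zeta$ has depth at most $\Lambda$.
\end{lemma}

The point is that $\Lambda$ does not depend on $n$.

\begin{proof}
Add to $\cJ$ the edgeless graphs on at most $3w$ vertices. Call a quantity \emph{small} if it is bounded independently of $n$. The \emph{span} of a short walk avoiding $Z$ is the diameter of its image under $\zeta$ in the tree of zones. In $\Gamma$, the map $\zeta$ moves by at most $1$ along a short edge avoiding $Z$.

\medskip\noindent\textbf{Set-up.}
We perform a small number of \emph{rounds}, each an application of Lemma~\ref{replace}. We maintain a small number $\rho$ that bounds all radii used so far, and a set $O$ with $Z\subseteq O\subseteq B(Z,\rho)$ in the current network. By Lemma~\ref{replace}(i) these radii remain small. Initially $O=Z$. Surviving vertices never leave $O$, and hubs at vertices of $Z$ join it. A mobile hub $c_i$ gets $\zeta(c_i)=\zeta(x_i)$. Mobile hulls avoid $O$, so $\zeta$ moves by a small amount along each short edge avoiding $O$. A piece containing a replaced bridge is understood to contain the edges that replace it.

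A short path in the current network \emph{projects} to a short walk in $\Gamma$. For this we undo the rounds, replacing each hub by its $x_i$ and its edges by paths in the hull. Lengths grow by a small factor. If the path avoids $O$, then its projection avoids all earlier versions of $O$. We call a short walk in $\Gamma$ \emph{remote} if it avoids all versions of $O$.

A \emph{cell} is a connected set $C$ of non-root vertices of $\Gamma$, at which no edge has been deleted or added, such that $N(C)\subseteq O\cup S_C$ for a set $S_C$ of at most $2w$ vertices. Let $E(C)$ be the set of edges at $C$. In a family of cells these sets are disjoint. A family $\cC'$ \emph{catches} $\cC$ if for every small $L$ there is a small $L'$ such that every remote walk of span at least $L'$ in a member of $\cC$ has a subwalk of span at least $L$ in a member of $\cC'$.

\medskip\noindent\textbf{Shrinking a cell.}
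Let $C$ be a cell, $X$ a small set of vertices, and $g$ a small number. Mark $\zeta(x)$ for each active $x\in(X\cup S_C)\setminus O$. For each inactive vertex of $\Gamma$ in $X\cup S_C$, mark a zone containing it. Close the set of marked zones under medians, which at most doubles its size. Delete from $C$ the set $O$ and the original bags of all zones within distance $g+2$ of a marked zone.

Each component of the remaining tree of zones is joined to the deleted zones by at most two edges. So the components $C'$ of the rest of $C$ are cells. They avoid $X$, and on $N[C']\setminus O$ the map $\zeta$ stays more than $g$ away from the marked zones. They also catch $\{C\}$. Indeed, along a remote walk consider the distance of $\zeta$ from its initial value. Vertices of deleted bags account for a small number of values, so a walk of large span crosses a long interval containing none of them.

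We say that we \emph{shrink $C$ away from $X$}. If $R$ is small, we can make the new cells avoid $B(X\cup N(C),R)$: first enlarge $O$ to $B(Z,\rho+R)$, and take $g$ large. No radius in this proof depends on the numbers $g$. So we may take every $g$ to be large compared with all radii, including those chosen later.

\begin{claim}
Let $0\le k\le2w$ and let $\cC$ be a family of cells. After a small number of rounds, which only replace bridges contained in sets $E(C)$ with $C\in\cC$, we have the following. There is a family $\cC'$ that catches $\cC$. There are disjoint pieces of order at most $k$ at a small radius, each contained in some $E(C)$. Each member of $\cC'$ has been deleted as part of the interior of a replaced bridge, or is a cell whose edges lie in one of these pieces.
\end{claim}

\noindent\emph{Proof of the claim.}
For $k=2w$ take the sets $E(C)$. Assume the claim for $k\ge1$; we prove it for $k-1$. Put $m=k+|Z|$, and let $N$ exceed the number of sets of patterns with $m$ roots.

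Apply the claim for $k$, obtaining pieces $\cA_1$. Shrink each surviving cell away from the centres of its piece. Apply the claim to the new cells, obtaining $\cA_2$, and so on up to $\cA_N$. Deleted cells are simply kept in the family. For each surviving final cell $C$, let $A_i(C)$ be the set of edges at that component of the interior of a piece of $\cA_i$ which contains $C$. These bridges form a laminar family, and $A_1(C)\supseteq\dots\supseteq A_N(C)$. Fix at most $k$ centres on the boundary of each. Let $\rho$ be a common radius, and define $s,\sigma$ from the current constants. By the choice of $g$:
\begin{itemize}
\item[$(*)$] Let $x$ be an active centre of $A_i(C)$ with $d(x,Z)>\sigma$. Then no short path of length at most $11\sigma$ that starts in $x$ and avoids $O$ meets a bridge $A_j(C')\subseteq A_i(C)$ with $j>i$.
\end{itemize}

Among these bridges, consider those that are framed by their centres and $Z$ and are free. Replace the maximal ones. Call the networks before and after this round $\Gamma_1$ and $\Gamma^\circ$. Let $C$ be a cell that survives, so that no $A_i=A_i(C)$ is free.

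Suppose that $\Gamma^\circ$ has $m$ paths from $\partial A_1\cup Z$ to $\partial A_N\cup Z$ that are pairwise $1000\sigma$ apart. Each meets every set $\partial A_i\cup Z$, which is covered by at most $m$ balls of radius $2\rho$. So there are exactly $m$ such balls, each met by its own path. Their centres are more than $900\sigma$ apart in $\Gamma^\circ$.

We check that these centres frame $A_i$ in $\Gamma_1$. By Lemma~\ref{replace}(i) they are more than $\sigma$ apart. Consider a short path of length at most $10\sigma$ in $A_i$ between two hulls. It starts, say, in a mobile hull. By $(*)$ it survives in $\Gamma^\circ$ until it reaches $O$ or the other hull, which is impossible.

Enlarge the paths by radius $4s$ in $\Gamma^\circ$, and apply Lemma~\ref{replace}(iv). We obtain connected subgraphs $T_1,\dots,T_m$ of $\Gamma_1$, pairwise $K$ apart, each containing one hull of every $A_i$. By $(*)$, for a mobile centre $x$ of $A_i$ the vertices of $V(A_i)\cap B(x,s)$ survive, so they lie in the same subgraph as $x$. Number the hulls accordingly. By the choice of $N$, there are $i<j$ such that $A_i^\bullet$ and $A_j^\bullet$ have the same patterns. By $(*)$ once more, $A_j$ witnesses that $A_i$ is free. This is a contradiction.

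By Lemma~\ref{netmenger}, a union $S$ of $m-1$ balls of small radius separates $\partial A_1\cup Z$ from $\partial A_N\cup Z$ in $\Gamma^\circ$. Each vertex of $Z$ needs its own ball. Add to $A_N$ all edges at components of $\Gamma^\circ-S$ that meet $\partial A_N$. This gives a piece between $A_N$ and $A_1$ with boundary in $S$. So every surviving cell lies in a piece of order at most $k-1$ at a small radius $R$. We may assume that $O\subseteq B(Z,R)$.

These pieces may cut through other cells, and we next make them do so in only a few ways. Let $A$ be one of them, with centres $X$, and let $C$ be any surviving cell. The \emph{signature} of $A$ at $C$ records:
\begin{itemize}
\item the number $|X\cap C|$, and whether $A$ contains $E(C)$, avoids it, or neither;
\item which vertices of $S_C$ are within $R$ of $X\cap C$, and which are within $R$ of $X\cup Z$;
\item for each other vertex of $S_C$, whether its edges are in $A$.
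\end{itemize}
For each $C$, fix one representative of each signature that occurs. For all $C$ at once, replace $A\cap E(C)$ and $X\cap C$ by the corresponding sets of the representative. Call the results $A'$ and $X'$.

Let $v\in\partial A'$ lie in no cell. By the last entry of the signatures, $v$ is within $R$ of $X\cup Z$. Any vertex outside the cells that is within $R$ of $X\cup Z$ is within $2R$ of $X'\cup Z$, since a path from a centre in $C$ leaves $C$ through $O\cup S_C$. A vertex of $\partial A'$ in a cell $C$ is within $R$ of $X'\cap C$, or of a vertex of $N(C)$ that is within $R$ of $X\cup Z$. Hence $A'$ has order at most $k-1$ at radius $3R$.

Shrink every surviving cell $C$ so as to avoid the $R$-balls around $N(C)$ and around the centres in $C$ of its representatives. There is a small number of these centres. No new cell meets any $\partial A'$, so each $A'$ contains or avoids its edge set. Apply Lemma~\ref{isolate} inside $E(C_0)$, for each $C_0\in\cC$, with these edge sets as atoms. This proves the claim.\hfill$\blacksquare$

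\medskip\noindent\textbf{Conclusion.}
Shrink the set of all non-root vertices away from the roots; this operation did not need connectedness. Apply the claim with $k=0$ to the resulting cells, and enlarge $O$ to $B(Z,\rho)$. Let $\Gamma'$ be the final network.

Let $Q$ be a short path in $\Gamma'$ that starts in a root and avoids $O$. It cannot enter a piece of order $0$, so it meets no member of $\cC'$. No vertex $x_i$ of the frame of a replaced bridge lies in a member of $\cC'$ either. So every subwalk of the projection of $Q$ inside a member of $\cC'$ has small length. By the catching property, the projection has small span.

Resolve $\Gamma'$ by Theorem~\ref{resolve} for $p-1$, and compose the reductions. Suppose that the image of a root $y$ lies in the final region of $v$, where $v\neq y$. Then $\Gamma'$ has a short path of bounded length from $y$ to an active vertex $u$ of the region of $v$ in $\Gamma'$.

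If this path avoids $O$, then $u$ is $v$ or a mobile hub. So its projection extends to $v$ by a small number of steps inside mobile hulls. If it meets $O$, stop at its first vertex in $O$, continue for at most $\rho$ steps to $Z$, and project. Stop the projection at its first vertex in $Z$. In both cases we get a walk of bounded length and small span from $y$ to $v$ or $Z$. As $y$ lies in the root bag, the lemma follows.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{resolve}]
We may assume that $K$ is large in terms of $p$ and $w$. For fixed $p$, the case $n=1$ implies the general case by induction on $n$. Indeed, resolve the parts below the top zone, plug them in, and resolve the result, using Lemma~\ref{plug}. If $p=0$ and $n=1$, then the components formed by the short edges have bounded diameter, and we contract them. So let $p\ge1$ and $n=1$, and assume the theorem for $p-1$.

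Contract the components of the union of the $w$-balls around the apices. Then, as long as two apices are closer than a large constant to be fixed below, contract a geodesic between them. This is a bounded reduction. Let $Z$ be the resulting set of apices, and add it to the roots and to all bags. Now the active vertices outside $Z$ in any bag are covered by $p$ sets of diameter at most $w$.

We define new zones from the top down. For a node $t$, let $\Sigma_t$ be its adhesion set towards its parent, or the set of roots if $t$ is the root. The zone with top node $t$ consists of $t$ and all its descendants whose bags contain an active vertex of $\Sigma_t\setminus Z$. Its apices are $\Sigma_t$ and one vertex from each of the $p$ sets of the bag of $t$. In every bag of this zone, one of the $p$ sets is within $w$ of an apex, so $p-1$ sets suffice. Moreover, an active vertex outside $Z$ occurs only in one zone and its children.

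Let $T$ be a constant, to be fixed below. Group the zones into \emph{slabs} of $T$ consecutive depths. For the top node $t$ of a slab, let $Y_t$ be the part of $\Gamma$ below $t$, with roots $\Sigma_t$. From the bottom up, we construct resolutions $G_t$ of $(Y_t,K)$.

Plug the resolutions for the child slabs into $Y_t$. Contract the edges that join a vertex $z\in Z$ to its images in these resolutions. Call the result $\Gamma_t$. We refer to the other active vertices coming from the children's resolutions as \emph{terminals}. The network $\Gamma_t$ is clean for $2K+2$. It has a $(p-1,T)$-layout whose parameter does not depend on $T$. Let $\Lambda$ be given by Lemma~\ref{cut}, and put $T=\Lambda+3$. Every short edge added by plugging has an end outside $Z$ at which $\zeta$ has depth at least $T-2$. So the paths provided by Lemma~\ref{cut} are paths of $\Gamma$ and contain no terminal.

Take the $D$-resolution from Lemma~\ref{cut}. For each root that has such a path to some $z\in Z$, choose one. For each $z$, contract the union of $R_z$ and the regions along the chosen paths to $z$. Call the result $G_t$. It is a $D'$-resolution of $\Gamma_t$, for a bounded $D'$, and:
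\begin{enumerate}[label=(\alph*)]
\item the region of each $z\in Z$ is a single vertex, which we again call $z$;
\item if the image of a root $y$ is not in $Z$ and lies in $R_v$, then $v$ is not a terminal and $d_\Gamma(v,y)\le D$;
\item roots with the same image are at distance at most $4D$ in $\Gamma$.
\end{enumerate}
For (c), note that a root with image $z$ is within $D$ of $Z$ or of a chosen path, by Lemma~\ref{cut}. By (c) for the child slabs, a short path in $\Gamma_t$ gives one in $\Gamma$ that is longer by a factor of at most $4D+1$. So $Z$ is as spread out in $\Gamma_t$ as we have assumed, provided that the constant at the start was large enough. By Lemma~\ref{plug}, $(G_t,1)\preceq(Y_t,K)$.

It remains to see that the constants of these reductions do not accumulate. Vertices of $Z$ and inactive vertices always have single-vertex regions. Any other vertex $v$ occurs in one slab and possibly in its children. After the step for that slab, the region of $v$ changes only where it contains a terminal of the next slab. By (b), what is added there contains no root outside $Z$. So the region never changes again. Thus regions are affected by at most three consecutive levels of slabs, and (R1) holds with a bounded constant.

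For (R2), suppose that the region of $v$ in $G_t$ contains the image of a root $y$. If this image is not in $Z$, then $d_\Gamma(v,y)\le D$ by (b). If it is $z\in Z$, consider the step at which the region first contains $z$. Just before, it contained $v$ itself or a terminal within distance $D'$ of $z$. So $d_\Gamma(v,z)$ is bounded as well. Now consider the step at which two regions first touch. Just before, they contained vertices at distance at most $D'$ in that $\Gamma_t$. By what we have just shown, the two original vertices are at bounded distance in $\Gamma$. The remaining conditions are preserved at every step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $h$ so that some graph in $\cH$ is a minor of $H_h$. Then $G$ has no $K$-fat $H_h$ minor. By Lemma~\ref{tw}, $G$ is quasi-isometric to a graph $G_1$ of bounded tree-width $w$. For some bounded $K_1$, the graph $G_1$ has no $K_1$-fat minor in $\cH$. So $(G_1,K_1)$ is clean, and it has a $(w+1,1)$-layout. Apply Theorem~\ref{resolve} with $\cJ=\{\dot H:H\in\cH\}\cup\{\dot H_h\}$, and let $G_2$ be the resolution.

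Regard $G_2$ as an ordinary graph. By (R1) and (R2), mapping each vertex of $G_1$ into its region is a quasi-isometry with bounded constants. Suppose that some $H\in\cH$ is a minor of $G_2$. As all edges of $G_2$ are long, subdividing them twice gives a model of $\dot H$ in the network $G_2$. This model is emulated by a $K_1$-model of $\dot H$ in $G_1$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have only treated finite graphs, and the constants we obtain are enormous. For disjoint unions of cycles the quasi-isometry can be chosen to have only additive error~\cite{ABBD}. Our proof does not give this.

Theorem~\ref{main} cannot be extended to all planar graphs, because of $K_{2,2,2}$~\cite{ADG26}. However, Section~\ref{sec:main} uses the excluded Halin minor only through Theorem~\ref{menger} and Lemma~\ref{tw}. This suggests that, for planar graphs, the coarse Menger property is the only obstacle.

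\begin{conjecture}
Let $H$ be planar. Suppose that, for every $K$, the graphs with no $K$-fat $H$ minor have the coarse Menger property. Then Conjecture~\ref{conj} holds for $H$.
\end{conjecture}

For non-planar $H$ the tree-width is unbounded, and our method does not apply as it stands. In particular, we do not address the cases $K_5$ and $K_{3,t}$.

\begin{thebibliography}{99}
\small
\bibitem{ACK} T.~Abrishami, J.~Czy\.zewska, K.~Kluk, M.~Pilipczuk, M.~Pilipczuk and P.~Rz\k{a}\.zewski, On coarse tree decompositions and coarse balanced separators, preprint, 2025.
\bibitem{A} S.~Albrechtsen, A coarse Menger theorem for hyperbolic graphs, finitely presented groups, and more, arXiv:2606.17605.
\bibitem{ABBD} S.~Albrechtsen, M.~Bonamy, R.~Bourneuf and J.~Davies, The coarse Erd\H{o}s--P\'osa theorem, arXiv:2609.29414.
\bibitem{AD} S.~Albrechtsen and J.~Davies, Counterexample to the conjectured coarse grid theorem, arXiv:2508.15342.
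\bibitem{ADG25} S.~Albrechtsen, M.~Distel and A.~Georgakopoulos, Excluding $K_{2,t}$ as a fat minor, arXiv:2510.14644.
\bibitem{ADG26} S.~Albrechtsen, M.~Distel and A.~Georgakopoulos, Small counterexamples to the fat minor conjecture, arXiv:2601.05761.
\bibitem{AJKW} S.~Albrechtsen, R.~W.~Jacobs, P.~Knappe and P.~Wollan, A characterisation of graphs quasi-isometric to $K_4$-minor-free graphs, arXiv:2408.15335.
\bibitem{DHIM} J.~Davies, R.~Hickingbotham, F.~Illingworth and R.~McCarty, Fat minors cannot be thinned (by quasi-isometries), arXiv:2405.09383.
\bibitem{DNSS} A.~Divoux, T.~Nguyen, A.~Scott and P.~Seymour, Asymptotic structure.~V. The coarse Menger conjecture in bounded path-width, arXiv:2509.08762.
\bibitem{FP} K.~Fujiwara and P.~Papasoglu, A coarse-geometry characterization of cacti, preprint, 2023.
\bibitem{GP} A.~Georgakopoulos and P.~Papasoglu, Graph minors and metric spaces, \emph{Combinatorica} 45 (2025).
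\bibitem{Hick} R.~Hickingbotham, Graphs quasi-isometric to graphs with bounded treewidth, preprint, 2025.
\bibitem{Man} J.~F.~Manning, Geometry of pseudocharacters, \emph{Geom.\ Topol.} 9 (2005), 1147--1185.
\bibitem{NSS} T.~Nguyen, A.~Scott and P.~Seymour, A counterexample to the coarse Menger conjecture, arXiv:2401.06685.
\bibitem{NSS1} T.~Nguyen, A.~Scott and P.~Seymour, Asymptotic structure.~I. Coarse tree-width, arXiv:2501.09839.
\bibitem{NSS3} T.~Nguyen, A.~Scott and P.~Seymour, Asymptotic structure.~III. Excluding a fat tree, arXiv:2509.09035.
\bibitem{RS5} N.~Robertson and P.~Seymour, Graph minors.~V. Excluding a planar graph, \emph{J.\ Combin.\ Theory Ser.~B} 41 (1986), 92--114.
\bibitem{RS13} N.~Robertson and P.~Seymour, Graph minors.~XIII. The disjoint paths problem, \emph{J.\ Combin.\ Theory Ser.~B} 63 (1995), 65--110.
\bibitem{Thomas} R.~Thomas, A Menger-like property of tree-width: the finite case, \emph{J.\ Combin.\ Theory Ser.~B} 48 (1990), 67--76.
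\end{thebibliography}

\end{document}
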